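# Optimal Non-Monotone Submodular Maximization in Logarithmically Many Rounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give algorithms with the best possible approximation ratio for maximizing a non-negative submodular function under a cardinality or matroid constraint, in the value-oracle model. In each case the optimal ratio is a computable constant, a first-order version of Vondrák's symmetry gap. Exceeding it takes exponentially many queries. Coming within $\varepsilon$ of it takes polynomial time and $O_\varepsilon(\log n)$ adaptive rounds, and only a nearly linear number of queries under a cardinality constraint. Previously, no algorithm was known to be optimal for either problem, even with unlimited adaptivity. The ratio attainable in polylogarithmically many rounds rises from $1/e\approx0.367$ to more than $0.464$.

## 1. Introduction

Let $f:2^N\to\mathbb R_{\ge0}$ be submodular, with $|N|=n$, and given by a value oracle. We want to maximize $f$ over the sets of size at most $k$, or over the independent sets of a matroid. A *round* is a batch of value queries that depends only on the answers to earlier batches.

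### Previous results

*Sequential algorithms.* The ratio $1/e$ [13] was improved to $0.401$ by Buchbinder and Feldman [4], to $4/9$ by Aggarwal and Lu [2], and to $2\sqrt3-3\approx0.4641$ by Aggarwal and Du [1].

*Hardness.* The bound $0.478$ of Oveis Gharan and Vondrák [14] and Qi [16] was improved to $8/17$ by Feldman and Kuhnle [12] and to $\beta_*\approx0.47044$ by Aggarwal and Lu [2]. These bounds all use Vondrák's symmetry gap [18].

*Parallel algorithms.* To our knowledge, the best ratio in polylogarithmically many rounds was $1/e-\varepsilon$.

- For a cardinality constraint, Ene and Nguyen [10] obtain it in $O_\varepsilon(\log n)$ rounds using the multilinear extension. Chen, Chen and Kuhnle [9] obtain it with $O_\varepsilon(\log n\log k)$ rounds and $O_\varepsilon(n\log n\log k)$ queries.
- For matroids it is known in $O_\varepsilon(\log^2n)$ rounds [7, 11].

With polynomially many queries, any constant ratio needs $\Omega(\log n/\log\log n)$ rounds [3].

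### New results

A smooth function on a box is **DR** if all entries of its Hessian are non-positive.

**Definition.** A *gap instance* consists of an integer $m\ge1$, a rational vector $p\in(0,1)^m$, and a non-negative DR function $\Phi(a,b)$ on $[0,1]^m\times[0,1]^m$ with $\Phi(\mathbf 1,\mathbf 0)>0$, such that
$$e_c\Phi:=(1-p_c)\,\partial_{a_c}\Phi-p_c\,\partial_{b_c}\Phi=0\quad\text{whenever }a=b,\qquad c=1,\dots,m.\tag{1}$$
Taking infima over all gap instances and all positive rational vectors $\omega$, put
$$\alpha_{\rm mat}=\inf\frac{\max\{\Phi(y,y):y\le p\}}{\Phi(\mathbf 1,\mathbf 0)},\qquad
\alpha_{\rm card}=\inf\frac{\max\{\Phi(y,y):\langle\omega,y\rangle\le\langle\omega,p\rangle\}}{\Phi(\mathbf 1,\mathbf 0)}.$$

Think of $m$ classes of elements, where a hidden optimum occupies a $p_c$ fraction of class $c$. The variables $a_c$ and $b_c$ are the selected fractions of the optimal and non-optimal elements of that class. Condition (1) says that the two kinds of elements have equal marginal values as long as they are treated alike. No symmetry group is required.

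**Theorem 1.** For every $\varepsilon>0$, a randomized algorithm with expected ratio $\alpha_{\rm card}+\varepsilon$ under a cardinality constraint needs $e^{\Omega_\varepsilon(n)}$ queries. The same holds for ratio $\alpha_{\rm mat}+\varepsilon$ under a partition matroid.

**Theorem 2 (main result).** For every $\varepsilon>0$ there are randomized algorithms, running in time $O_\varepsilon(1)\cdot\mathrm{poly}(n)$, with the following guarantees.

**(a)** Under a cardinality constraint $k$, the expected ratio is at least $\alpha_{\rm card}-\varepsilon$, using $O_\varepsilon(\log(2n/k))$ rounds. The number of queries is $O_\varepsilon(n\log(2n/k))$ if $k\ge k_0=O(\varepsilon^{-2})$, and $O_\varepsilon(n\log^2n)$ otherwise.

**(b)** Under any matroid constraint, the expected ratio is at least $\alpha_{\rm mat}-\varepsilon$, using $O_\varepsilon(\log n)$ rounds. The same holds for maximizing the multilinear extension of $f$ over any down-closed polytope $P\subseteq[0,1]^N$ that contains the unit vectors and has a polynomial-time separation oracle.

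**Theorem 3.** Both constants can be computed to any precision, and the algorithms can be constructed effectively from $\varepsilon$.

So $\alpha_{\rm card}$ and $\alpha_{\rm mat}$ are the exact approximation thresholds, and restricting to logarithmically many rounds does not lower them. The number of rounds is optimal up to a factor $O(\log\log n)$. Combining Theorem 1 with the algorithm of [1], and Theorem 2 with the hardness result of [2], gives
$$0.4641<2\sqrt3-3\le\alpha_{\rm mat}\le\alpha_{\rm card}\le\beta_*<0.4705 .$$
These numerical bounds are our only use of [1, 2].

We do not find closed forms for the constants or narrow this interval. The dependence on $\varepsilon$ is enormous. Rounds count only queries to $f$, not accesses to the constraint.

### Idea of the proof

Given a feasible fractional point $x$, group the elements by the value of $x_i$. The objective and the unknown optimum $o$ then define something resembling a gap instance.

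If it nearly satisfies (1), then by the definition of the threshold some solution that treats each group uniformly is good. Otherwise, the violation of (1) has the form $\langle g,o-x\rangle$ for a vector $g$ that we can sample. The minimax theorem merges the two cases into one inequality, and online learning makes $\langle g,o-x\rangle$ small on average.

The main difficulty is that $x$ can have $\log n$ scales, while the number of groups must be constant. We merge all tiny coordinates into one *sparse* group. Section 4 shows that an ordinary class can simulate this group.

Turning the absence of gap instances into an algorithm is in the spirit of Raghavendra [17]. Inequalities with an error term $\langle g,o-x\rangle$ are the "upper-linearizability" of Pedramfar and Aggarwal [15], and explicit ones underlie [1, 2]. Section 3 adapts Vondrák's smoothing argument [18]. The update in Section 5 is inspired by proportional response dynamics [19].

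## 2. Preliminaries

Write $t^\pm=\max(\pm t,0)$, $x(S)=\sum_{i\in S}x_i$, $f(X\mid S)=f(S\cup X)-f(S)$, and $\partial_if(S)=f(S+i)-f(S-i)$. *Antitone* means non-increasing in every variable.

The random set $\mathsf R(x)$ contains each $i$ independently with probability $x_i$. The multilinear extension $F(x)=\mathbb Ef(\mathsf R(x))$ is DR, and $\partial_iF(x)=\mathbb E\,\partial_if(\mathsf R(x))$. We put $\mathrm{OPT}=\max_PF$, where $P$ is the constraint polytope.

DR functions are concave along non-negative directions. They are closed under non-negative combinations and under substitution of affine maps with non-negative coefficients. We use four further facts.

**(F1)** Let $\Phi\ge0$ be DR on a box. If every coordinate of a point moves at most a $t$ fraction of the way to its upper bound, then $\Phi$ keeps at least a $1-t$ fraction of its value. The same holds for lower bounds. To see this, extend the move by the factor $1/t$ and use concavity.

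**(F2)** If a random set $B$ contains each element with probability at most $t$, not necessarily independently, then $\mathbb Ef(B)\ge(1-t)f(\emptyset)$ [5, Lemma 2.2].

**(F3)** If $U$ contains its elements independently, then $\sum_i\Pr[i\notin U]\,\mathbb E[\partial_if(U)^-]\le\mathbb Ef(U)$. Indeed, adding all elements with negative marginal to $U$ shows that $\sum_{i\notin U}\partial_if(U)^-\le f(U)$. Moreover, $\partial_if(U)$ is independent of whether $i\in U$.

**(F4)** A point $x$ of a matroid polytope can be rounded, in polynomial time and without value queries, to an independent set of expected value at least $F(x)$ [6, 8, 18]. In particular, $\mathrm{OPT}$ is then the discrete optimum.

Fix a smooth non-increasing function $\chi_0$ that equals $1$ on $(-\infty,0]$ and $0$ on $[1,\infty)$. Given $p$, write
$$u=(a,b),\qquad y_c=p_ca_c+(1-p_c)b_c,\qquad q=\min_c\min(p_c,1-p_c),$$
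$$Q(y)=(m+2)^2-\Big(1+\sum_cy_c\Big)^2 .$$
Then $1\le Q\le(m+2)^2$. As a function of $u$, $Q$ has all first partial derivatives at most $-2q$ and all second partial derivatives at most $-2q^2$.

## 3. Gluing and hardness

**Lemma 4.** For all $M,\beta>0$ there is $r>0$ with the following property. Let $\Phi,\Psi$ be smooth functions on a box, and let $d$ be a smooth vector-valued map whose first and second derivatives have norm at most $M$. Suppose that $\Delta=\Psi-\Phi$ satisfies
$$|\Delta|\le M|d|(|d|+r),\qquad|\nabla\Delta|\le M(|d|+r).$$
Then there is a smooth function $\chi\in[0,1]$ of $|d|$, equal to $1$ for $|d|\le r$ and to $0$ for $|d|\ge1$, such that
$$\nabla^2(\Phi+\chi\Delta)=(1-\chi)\nabla^2\Phi+\chi\nabla^2\Psi+\mathcal E,$$
where every entry of $\mathcal E=\nabla\chi\nabla\Delta^{\top}+\nabla\Delta\nabla\chi^{\top}+\Delta\nabla^2\chi$ has absolute value at most $\beta$.

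*Proof.* Take $r=e^{-2\ell}$ and $\chi=\chi_0(\ln(|d|/r)/\ell)$ for large $\ell$. Then $\mathcal E=0$ unless $r\le|d|\le\sqrt r$. In that range,
$$|\Delta|\le2M|d|^2,\quad|\nabla\Delta|\le2M|d|,\quad|\nabla\chi|=O_M\Big(\frac1{\ell|d|}\Big),\quad|\nabla^2\chi|=O_M\Big(\frac1{\ell|d|^2}\Big).$$
Hence $\mathcal E=O_M(1/\ell)$. ∎

**Proof of Theorem 1.** Take a gap instance, and in the cardinality case weights $\omega$, with ratio within $\varepsilon/2$ of the infimum. In the matroid case put $\omega=\mathbf 1$.

Let $\Psi(a,b)=\Phi(y,y)$, which is DR, and let $d=a-b$. By (1), $\Psi-\Phi$ and its gradient vanish when $a=b$. So Lemma 4 applies by Taylor's theorem. For any $\beta>0$, the function
$$\Phi'=(1-\chi)\Phi+\chi\Psi+\beta q^{-2}Q(y)$$
is non-negative and DR, and $\Phi'(\mathbf 1,\mathbf 0)\ge\Phi(\mathbf 1,\mathbf 0)$. When $|a-b|\le r$, it equals $\varphi(y):=\Phi(y,y)+\beta q^{-2}Q(y)$.

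Split $N$ into classes $N_c$ with sizes proportional to $\omega_c$ and with $p_c|N_c|$ integral. Choose $O_c\subseteq N_c$ uniformly at random with $|O_c|=p_c|N_c|$. Let $a_c(S)$ and $b_c(S)$ be the fractions of $O_c$ and $N_c\setminus O_c$ that lie in $S$. Then $f(S)=\Phi'(a(S),b(S))$ is non-negative and submodular.

The constraint is $|S\cap N_c|\le|O_c|$ for all $c$ in the matroid case, and $|S|\le\sum_c|O_c|$ in the cardinality case. In both cases $\mathrm{OPT}\ge\Phi(\mathbf 1,\mathbf 0)$.

The numbers $y_c(S)=|S\cap N_c|/|N_c|$ do not depend on the sets $O_c$. For fixed $S$, Hoeffding's inequality for sampling without replacement gives $|a(S)-b(S)|\le r$, and hence $f(S)=\varphi(y(S))$, except with probability $e^{-\Omega(n)}$.

Fix the algorithm's coins and run it on $S\mapsto\varphi(y(S))$, counting its output as a query. Suppose it makes at most $e^{\kappa n}$ queries for a small enough $\kappa>0$. By a union bound, with probability $1-o(1)$ it runs identically on $f$. Its expected value is therefore at most the maximum of $\varphi$ over feasible $y$, plus $o(1)$. Taking $\beta$ small finishes the proof. ∎

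## 4. Certificates

Fix $\gamma\le1/16$ with $1/\gamma$ an integer, and a rational $p\in(0,1)^m$. We add a variable $s\ge0$, which will be the sampling intensity of the sparse group. Fix a region $Y$ of one of two kinds.

- **Box:** $Y=\{(y,s):0\le y\le p,\ 0\le s\le1\}$. Here $\alpha=\alpha_{\rm mat}$.
- **Budget:** $Y=\{(y,s)\in[0,1]^m\times\mathbb R_{\ge0}:\langle\omega,y\rangle+\omega_0s\le\langle\omega,p\rangle+\omega_0\}$, with positive rational weights such that $s\le2/\gamma$ on $Y$. Here $\alpha=\alpha_{\rm card}$.

For an integer $L\ge2/\gamma$, put $A=L+2+1/q$. A **model** is a pair $(G,H)$ of DR functions of $(u,s)\in[0,1]^{2m}\times[0,L]$ such that:

- $G$ and $H$ take values in $[0,A]$ and are non-decreasing in $s$;
- $D:=H-G$ is antitone and $D\le1$.

Models form a convex set. In the application, $D$ is the marginal value of the sparse part of the optimum. We identify $(y,s)$ with the *diagonal* point $(y,y,s)$.

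Let $\xi_c$ be uniform on $[\gamma p_c,2\gamma p_c]$ for $c=1,\dots,m$. Let $\xi_0\in[\gamma/2,\gamma]$ have density $\pi(t)\propto(t-\gamma/2)^4(\gamma-t)^4$. Take these independently and define the random map
$$\tau(a,b,s)=\big((1-3\gamma)a+\xi,\ (1-3\gamma)b+\xi,\ (1-3\gamma)s+\xi_0(1+s)\big).$$
It preserves the domain and the diagonal. It also maps $Y$ into $Y$, because $\tau(y,s)\le(1-2\gamma)(y,s)+2\gamma(p,1)$.

Given a finite grid $\mathcal G\subset[0,1]^m\times[0,L]$, define the following linear functionals of a model.

- The **outputs** are $\mathbb E\,G(\tau(y,s))$ for $(y,s)\in\mathcal G\cap Y$.
- The **tests** are $0$, $-D(\mathbf 1,\mathbf 1,L)$, and, for $(y,s)\in\mathcal G$ and $c\le m$,
$$\pm\mathbb E\,(e_cG)(\tau(y,s))\qquad\text{and}\qquad\mathbb E\,(D-\partial_sG)(\tau(y,s)).$$

**Proposition 5.** There are $L$, $\eta>0$ and $\mathcal G$, depending only on $\gamma$ and $p$, such that every model whose tests are all at most $\eta$ has an output of at least $(1-8\gamma)\alpha H(\mathbf 1,\mathbf 0,0)-4\gamma$.

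*Proof.* We turn the model into a gap instance with $m+1$ classes. Constants are chosen in the order $\beta,L,\zeta,r,\eta,\mathcal G$, and none depends on the model. Choose $\beta>0$ with
$$3\beta q^{-2}(m+2)^2\big(1+\ln(1+2/\gamma)\big)\le\gamma.\tag{2}$$
We will introduce one more variable $z\in[0,1]$. Call a function *$\beta$-DR* if each second partial derivative is at most $\beta(1+s)^{-j}$, where $j\in\{0,1,2\}$ counts its differentiations in $s$ or $z$.

**Step 1: smoothing.** Put
$$G_0=\mathbb E\,G\circ\tau+\gamma^2s,\qquad D_0=(1-3\gamma)\,\mathbb E\,D\circ\tau+\eta,\qquad H_0=G_0+D_0 .$$
Note that $H_0=\mathbb E\,[(1-3\gamma)H+3\gamma G]\circ\tau+\gamma^2s+\eta$. So $G_0$ and $H_0$ are non-negative, DR and non-decreasing in $s$, and $D_0$ is antitone.

The corner test gives $D\ge-\eta$ everywhere, so $0\le D_0\le2$. Two applications of (F1) give
$$H_0(\mathbf 1,\mathbf 0,0)\ge(1-3\gamma)^2(1-2\gamma)H(\mathbf 1,\mathbf 0,0)\ge(1-8\gamma)H(\mathbf 1,\mathbf 0,0).\tag{3}$$

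We claim two uniform bounds.

- **(B1)** $|\partial_{u_j}D_0|\le C_1$ and $|\partial_sD_0|\le C_1/(1+s)$, where $C_1=C_1(\gamma,p)$ does not depend on $L$.
- **(B2)** All derivatives of $G_0$ and $H_0$ of order at most $2$ in $u$ and at most $3$ in $s$ are bounded by some $C_2(\gamma,p,L)$.

First average over $\xi_1,\dots,\xi_m$ only. Suppose $\psi$ is antitone in $u$ and $|\psi|\le C$ on the range of $\tau$. Integrating in $\xi_c$ shows that $\partial_{a_c}+\partial_{b_c}$, applied to the average of $\psi\circ\tau$, is at most $2C/(\gamma q)$ in absolute value. Both summands are non-positive, so each obeys this bound.

Apply this to $\psi=D$, and to $\psi=\partial_{u_j}G$ and $\psi=\partial_{u_j}H$. The last two are bounded by $A/(\gamma q)$ by concavity, since $\tau$ keeps the $u$-coordinates in $[\gamma q,1-\gamma]$.

Averaging over $\xi_0$ is integration of the last argument $t$ against the kernel
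$$\frac1{1+s}\,\pi\Big(\frac{t-(1-3\gamma)s}{1+s}\Big).$$
Derivatives in $s$ fall on this $C^3$ kernel. Its first $s$-derivative has $L^1$ norm $O_\gamma(1/(1+s))$. This proves (B1) and (B2).

Next, $e_cG_0=(1-3\gamma)\mathbb E\,(e_cG)\circ\tau$. Since $\partial_sG\ge0$, also $\partial_sG_0\ge(1-3\gamma)\mathbb E\,(\partial_sG)\circ\tau+\gamma^2$. Take $\eta\le\gamma^2/6$ and $\mathcal G$ fine enough. Then the tests and (B2) give, on the whole diagonal,
$$|e_cG_0|\le2\eta,\qquad D_0-\partial_sG_0\le-\gamma^2/2.\tag{4}$$

**Step 2: saturating in $s$.** Let $\lambda(s)=\chi_0(\ln(1+s)/\ln L)$. It vanishes for $s\ge L-1$, and $|\lambda^{(j)}(s)|=O((1+s)^{-j}/\ln L)$ for $j=1,2$. For all $s\ge0$ define
$$G_1(u,s)=G_0(u,0)+\int_0^s\lambda(t)\,\partial_sG_0(u,t)\,dt,\qquad D_1=\lambda D_0,\qquad H_1=G_1+D_1 .$$
Then $G_1\ge0$, $G_1\le G_0$ for $s\le L$, and $D_1$ is non-negative and antitone. Integration by parts gives
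$$G_1=\lambda G_0+\int_0^s|\lambda'(t)|\,G_0(u,t)\,dt,\qquad H_1=\lambda H_0+\int_0^s|\lambda'(t)|\,G_0(u,t)\,dt .$$
So both functions are DR in $u$, and $|e_cG_1|\le2\eta$ on the diagonal.

The derivative $\partial_sG_1=\lambda\,\partial_sG_0$ is a product of non-negative antitone functions. Hence $G_1$ is DR.

In $\partial_sH_1=\lambda\,\partial_sH_0+\lambda'D_0$, the first term is antitone for the same reason. By (B1), the second term has $u$-derivatives $O_{\gamma,p}((1+s)^{-1}/\ln L)$ and $s$-derivative $O_{\gamma,p}((1+s)^{-2}/\ln L)$. Fix $L$ so large that $H_1$ is $\beta$-DR.

**Step 3: turning the second inequality of (4) into an equality.** Choose a smooth $\Gamma$ with $0\le\Gamma'\le1$, $\Gamma(t)\ge t^+$, and $\Gamma(t)=0$ for $t\le-\gamma^2/2$. Put
$$\widehat D=\lambda\cdot\big(\partial_sG_0+\Gamma(D_0-\partial_sG_0)\big).$$
The map $(t_1,t_2)\mapsto t_1+\Gamma(t_2-t_1)$ is non-decreasing in both arguments and is at least $t_2$. So $\widehat D$ is antitone and $\widehat D\ge D_1$. By (4), $\widehat D=\partial_sG_1$ on the diagonal.

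For $\zeta>0$, define the non-negative function
$$\Phi_0(u,s,z)=(1-z)G_1+zH_1+\zeta(1-e^{-z/\zeta})(\widehat D-D_1).$$
Its derivative $\partial_z\Phi_0=(1-e^{-z/\zeta})D_1+e^{-z/\zeta}\widehat D$ is antitone in all variables. By (B2), the Hessian of $\widehat D-D_1$ is uniformly bounded, and it vanishes for $s\ge L$. So we can fix $\zeta$ small enough that $\Phi_0$ is $2\beta$-DR.

**Step 4: gluing.** Let $\Psi(u,s,z)=G_1(y,y,s+z)$, which is non-negative and DR. Put $\Delta=\Psi-\Phi_0$ and
$$d=\big(a-b,\ z\,\chi_0(s-L)\big).$$
At points with $a=b$ and $z=0$ we have
$$\Delta=\partial_s\Delta=0,\qquad\partial_z\Delta=\partial_sG_1-\widehat D=0,\qquad\partial_{b_c}\Delta=-\partial_{a_c}\Delta=e_cG_1 .$$

For $s\le L$, the point $(u,s,z)$ is within distance $|d|$ of $(y,y,s,0)$. For $s\ge L$, $\Delta$ depends only on $u$. The Hessian of $\Delta$ is bounded in terms of constants already fixed. Taylor's theorem therefore gives
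$$|\Delta|\le M|d|(|d|+\eta),\qquad|\nabla\Delta|\le M(|d|+\eta),$$
with $M$ independent of $\eta$ and of the model. Enlarge $M$ so that it also bounds the derivatives of $d$.

Let $r$ be given by Lemma 4 for accuracy $\beta/(L+2)^2$, and take $\eta\le r$. For $s\ge L+1$, both $\chi$ and $\Delta$ depend only on $u$, so $\mathcal E$ vanishes there outside the $u$-block. Thus $\Phi_0+\chi\Delta$ is non-negative and $3\beta$-DR.

**Step 5: repairing.** Let $\Xi=Q(y)(1+\ln(1+s+z))$. Each second partial derivative of $\Xi$ is at most $-q^2(1+s)^{-j}$, with $j$ as above. Hence
$$\Phi=\Phi_0+\chi\Delta+3\beta q^{-2}\,\Xi$$
is positive and DR. Where $|d|\le r$, it equals $\Psi+3\beta q^{-2}\Xi$, which depends only on $(y,s+z)$.

Choose a rational $\rho>0$ with $\rho(L+1)/(1-\rho)<r$. Introduce class $m+1$ by
$$p_{m+1}=\rho,\qquad z=a_{m+1},\qquad s=\tfrac{1-\rho}{\rho}\,b_{m+1}.$$
Then $s+z=y_{m+1}/\rho$. On the new diagonal, $z=\rho s/(1-\rho)$, so $|d|<r$. Near that diagonal, $\Phi$ thus depends only on $y_1,\dots,y_{m+1}$. This implies (1), so $\Phi$ is a gap instance.

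In the budget case give the new class weight $\omega_0/\rho$. In both cases, feasible diagonal points satisfy $(y,s+z)\in Y$. By (2), their value is at most $\max_YG_0+\gamma$.

At the point $(a,b,s,z)=(\mathbf 1,\mathbf 0,0,1)$ we have $\chi=0$, so $\Phi\ge H_0(\mathbf 1,\mathbf 0,0)$ there. The definition of $\alpha$ and (3) now give
$$(1-8\gamma)\alpha H(\mathbf 1,\mathbf 0,0)\le\max_YG_0+\gamma\le\max_Y\mathbb E\,G\circ\tau+3\gamma .$$
Rounding the maximizer down to a fine enough grid keeps it in $Y$ and loses at most $\gamma$, by (B2). ∎

**Corollary 6.** There is a distribution on pairs (output, test), which we call a *certificate*, such that every model satisfies
$$\mathbb E\Big[\text{output}+\frac A\eta\,\text{test}\Big]\ge(1-8\gamma)\alpha H(\mathbf 1,\mathbf 0,0)-4\gamma.\tag{5}$$

*Proof.* For each model, some single pair satisfies the inequality. If some test exceeds $\eta$, use that test and $H\le A$. Otherwise use the test $0$ and Proposition 5.

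The slacks of the finitely many pairs are affine functions of the model. So the slack vectors form a convex set that misses the open negative orthant. The normal of a separating hyperplane is non-negative, and normalizing it gives the distribution. ∎

A certificate is a finite table that does not depend on $f$ or $n$.

## 5. Bounding the marginals

From now on, $P$ is a down-closed polytope containing $\mathbf 1/\Lambda$ for some $\Lambda\ge2$. We take $\alpha=\alpha_{\rm card}$ if $P$ is a cardinality polytope and $\alpha=\alpha_{\rm mat}$ otherwise. We assume that $1/\varepsilon\ge4$ is an integer.

Let $T=\lceil\log_2\Lambda\rceil$, $B_0=\emptyset$ and $x^1=\mathbf 1/\Lambda$. For $t=1,\dots,T$:

1. Draw $R_t=\mathsf R(\varepsilon x^t/T)$ and set $B_t=B_{t-1}\cup R_t$.
2. In one round, compute $w_i^t=f(i\mid B_t)^+$ for all $i$.
3. Let $x^{t+1}$ maximize $\sum_ix_i^tw_i^t\ln x_i$ over $x\in P$.

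Put $B=B_T$, $w=w^T$ and $W=f(B)+\max_{v\in P}\langle w,v\rangle$.

**Lemma 7.** $\mathbb EW\le9\,\mathrm{OPT}/\varepsilon$.

*Proof.* We first show that any random set $V$ whose vector of marginal probabilities lies in $P/2$ has $\mathbb Ef(V)\le4\,\mathrm{OPT}$. Let $x$ maximize $F$ on $P/2$. First-order optimality, down-closedness and concavity give
$$\langle\nabla F(x)^+,v\rangle\le\langle\nabla F(x),x\rangle\le F(x)\qquad(v\in P/2).$$
By (F1) and concavity,
$$\tfrac12f(V)\le F(x\vee\mathbf 1_V)\le F(x)+\langle\nabla F(x)^+,\mathbf 1_V\rangle.$$
Taking expectations proves the claim. It applies to $B$ and to any random subset of $B$.

Next let $\vartheta_{t,i}=f(i\mid B_{t-1}\cup(R_t-i))^+\ge w_i^t$. Given the past, this number is independent of whether $i\in R_t$. Let $B'$ consist of all $i\in R_t$, over all $t$, with $\vartheta_{t,i}>0$. Inserting these elements in order of $t$ gives $f(B')\ge\sum_t\sum_{i\in R_t}\vartheta_{t,i}$. Therefore
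$$\frac\varepsilon T\sum_t\mathbb E\langle x^t,w^t\rangle\le\mathbb Ef(B')\le4\,\mathrm{OPT}.$$

We have $w\le w^t$ for all $t$, and by induction $x_i^t>0$ whenever $w_i>0$. First-order optimality in step 3 gives, for every $v\in P$,
$$\sum_{i:w_i>0}w_iv_i\frac{x_i^t}{x_i^{t+1}}\le\langle x^t,w^t\rangle .$$
By the AM–GM inequality, the average over $t$ of $x_i^t/x_i^{t+1}$ is at least $(x_i^1/x_i^{T+1})^{1/T}\ge\Lambda^{-1/T}\ge1/2$. So $\langle w,v\rangle\le\frac2T\sum_t\langle x^t,w^t\rangle$ for all $v\in P$. Altogether, $\mathbb EW\le(4+8/\varepsilon)\mathrm{OPT}$. ∎

## 6. One step of the algorithm

**Lemma 8.** Let $f\ge0$ be submodular, and let $w\ge0$ satisfy $\partial_if\le w_i$ everywhere. Put $W=f(\emptyset)+\max_{v\in P}\langle w,v\rangle$. Given $w$ and $x\in P$, two rounds of $O(n)$ queries produce a random set $S$ and random vectors $g,v$ such that:

1. $|g_i|\le C_\gamma w_i$, where $C_\gamma\ge1$ depends only on $\gamma$.
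2. $v\in(1+2\gamma)P$, and $S$ is contained in a set that, given $v$, is distributed as $\mathsf R(v)$.
3. For every $o\in P$ with $o\le(1-\gamma)\mathbf 1$,
$$\mathbb Ef(S)+\mathbb E\langle g,o-x\rangle\ge\alpha F(o)-22\gamma W.$$

If $W=0$ then $f\equiv0$. Otherwise we scale so that $W=1$.

### The procedure

**Classes.** Let $p_c=(1-\gamma)^c$ for $c\ge0$. For each $m$, take $L,A,\eta$ from Section 4 for $(p_1,\dots,p_m)$. Choose $m'>m$ so that $\delta=p_{m'}$ and $\mu=2\delta A/\gamma$ satisfy
$$\mu L\le\gamma,\qquad\delta A^2/\eta\le\gamma.\tag{6}$$
In particular, $\delta L\le\gamma$ and $\delta A\le1$.

Iterating $m\mapsto m'$ from $m=1$ gives $1/\gamma$ disjoint bands $\{i:p_{m'}<x_i\le p_m\}$. Select the band $I_1$ with the least $\sum w_ix_i$. This sum is at most $\gamma$. Use the parameters of this band from now on. They range over a finite set that depends only on $\gamma$.

Call $i$ *dense* if it lies in one of the classes $N_c=\{i:p_c<x_i\le p_{c-1}\}$ with $1\le c\le m$. Call $i$ *sparse* if it lies in $N_0=\{i:x_i\le\delta\}$.

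**Region.** For general $P$, let $Y$ be the box. For a cardinality polytope, let $\omega_c$ be the least multiple of $\gamma/m$ exceeding $|N_c|/k$, and let $\omega_0$ be the least multiple of $\gamma$ exceeding $x(N_0)/k$. Then $\langle\omega,p\rangle+\omega_0\le1+2\gamma$. These weights define a budget region $Y$, and only $O_\gamma(1)$ such regions can occur.

**First round.** Draw a set $U$ that independently contains each dense element with probability $1-\gamma$ and each sparse element $i$ with probability $Lx_i$. Compute
$$K=\{\text{dense }i\in U:\ \partial_if(U)\ge-Aw_i/\gamma^2\}.$$
Order $N_0$ by decreasing $x_i$. For $i\in N_0$ compute
$$h_i=f\big(i\mid U\cup\{\text{sparse elements before }i\}\big).$$
Put $I_2=\{i\in N_0:h_i<-w_i/\gamma\}$ and $I=I_1\cup I_2$.

**Samples.** A *sample at $(y,s)$* is drawn as follows. Toss independent coins, with heads probability $y_c$ for $i\in N_c$ and $s/L$ for $i\in N_0$. Keep the elements of $K\cup(U\cap N_0)$ whose coins show heads.

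**Second round.** Draw an output and a test from the certificate for $(p,Y)$. Apply independent copies of $\tau$ to their grid points. Let $S$ be a sample at the shifted output point. If the test has a grid point, let $R$ be a sample at the shifted test point. Define $\hat g$ by the table, with all other coordinates zero.

| Test | $\hat g_i$ | Coordinates |
|---|---|---|
| $\pm e_cG$ | $\pm(1-\gamma)\,\partial_if(R)$ | $i\in K\cap N_c$ |
| $D-\partial_sG$ | $\partial_if(R)^+$ | $i\in N_0$ |
| $-D(\mathbf 1,\mathbf 1,L)$ | $-h_i$ | $i\in N_0\setminus I_2$ |
| $0$ | $0$ | all |

Return $S$ and $g=(A/\eta)\hat g+w_I$, where $w_I$ is $w$ restricted to $I$.

### Proof of Lemma 8

**Properties 1 and 2.** Since $R\subseteq U$, every $i\in K$ satisfies $-Aw_i/\gamma^2\le\partial_if(R)\le w_i$. Also $\partial_if(R)^+\le w_i$, and $|h_i|\le w_i/\gamma$ on $N_0\setminus I_2$. This proves property 1.

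Let $(y,s)\in Y$ be the shifted output point. Put $v_i=y_c$ on $N_c$, $v_i=sx_i$ on $N_0$, and $v_i=0$ elsewhere. In the box case $v\le x$, and in the budget case $v(N)\le(1+2\gamma)k$. Replacing $K$ by the set of all dense elements turns $S$ into a superset distributed as $\mathsf R(v)$. This proves property 2.

For property 3, fix $o$ and let $O=\mathsf R(o)$ be independent of everything else.

**Preliminary estimates.** We have $\mathbb Ew(U)\le L+1/q$. So $\mathbb Ef(U)$ and $\mathbb Ef(U\cup O)$ are at most $A$. By (F3), $\sum_{\text{dense }i}\mathbb E[\partial_if(U)^-]\le A/\gamma$. Hence
$$\mathbb E\,w(\{\text{dense }i\in U\setminus K\})\le\gamma.\tag{7}$$

A sparse element avoids $U\cup O$ with probability at least $\gamma/2$. So (F3) also gives
$$\sum_{i\in N_0}x_i\,\mathbb E[\partial_if(U\cup O)^-]\le2\delta A/\gamma=\mu.\tag{8}$$

Telescoping along the order of $N_0$ gives
$$\sum_{i\in N_0}x_ih_i=\int_0^\delta f(\{i\in N_0:x_i>t\}\mid U)\,dt\ge-\delta f(U).\tag{9}$$
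Since $h_i\le w_i$, this implies $\mathbb E\sum_{i\in N_0}x_ih_i^-\le1+\delta A\le2$. By the definitions of $I_1$ and $I_2$,
$$\mathbb E\langle w_I,x\rangle\le3\gamma.\tag{10}$$

**The model.** For dense $i\in N_c$, put $o_i'=p_c+(1-\gamma)(o_i-x_i)$. Since $(1-\gamma)x_i\le p_c\le x_i$,
$$(1-\gamma)o_i\le o_i'\le(1-\gamma)o_i+\gamma x_i.\tag{11}$$
Let $Z=(O\cap N_0)\setminus(U\cup I_2)$. Define the vector $X=X(a,b,s)$ by
$$X_i=o_i'a_c+(1-o_i')b_c\ \text{ on }K\cap N_c,\qquad X_i=s/L\ \text{ on }U\cap N_0,$$
and $X_i=0$ elsewhere. Put
$$G=\mathbb EF(X)+\mu s,\qquad H=\mathbb EF(X+\mathbf 1_Z)+\mu s .$$

Both functions are DR and take values in $[0,A]$. Since $Z$ is disjoint from the support of $X$, the difference $D=H-G$ is antitone and at most $\mathbb Ew(Z)\le1$.

Both $X$ and $X+\mathbf 1_Z$ are supported in $U\cup O$. Hence $\partial_sG$ and $\partial_sH$ are at least
$$\mu-\frac1L\,\mathbb E\sum_{i\in U\cap N_0}\partial_if(U\cup O)^-=\mu-\sum_{i\in N_0}x_i\,\mathbb E[\partial_if(U\cup O)^-]\ge0,$$
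by (8). So $(G,H)$ is a model.

**Its value.** Let $\hat o$ equal $o\vee o'$ on dense elements and $o$ elsewhere. By (11), (F1) and $F(o)\le1$, we have $F(\hat o)\ge F(o)-\gamma$.

Averaging over $O$ shows that $H(\mathbf 1,\mathbf 0,0)$ is the expected value of $F$ at the vector that equals $o'$ on $K$, $o$ on $N_0\setminus(U\cup I_2)$, and $0$ elsewhere. We reach this vector from $\hat o$ by lowering coordinates. Lowering coordinate $i$ costs at most $w_i$ per unit. Each of the following costs at most $\gamma$ in expectation:

- lowering the dense coordinates to $o'$, by (11);
- deleting the dense elements outside $U$, by (11) and $\Pr[i\notin U]=\gamma$;
- deleting the dense elements of $U\setminus K$, by (7);
- deleting $U\cap N_0$, because $\delta L\le\gamma$.

Deleting $I$ costs at most $\langle w_I,o\rangle$. Thus $H(\mathbf 1,\mathbf 0,0)\ge F(o)-5\gamma-\mathbb E\langle w_I,o\rangle$. Using $\alpha\le1$ and (10), we get
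$$(1-8\gamma)\alpha H(\mathbf 1,\mathbf 0,0)\ge\alpha F(o)-16\gamma-\mathbb E\langle w_I,o-x\rangle.\tag{12}$$

**Its tests.** We claim that each test is at most $\mathbb E\langle\hat g,o-x\rangle+\delta A$, for the corresponding $\hat g$. Fix a diagonal point $(y,s)$. There $X$ does not depend on $o$, and given $U$, a sample $R$ at $(y,s)$ is distributed as $\mathsf R(X)$.

*The tests $\pm e_cG$.* By the chain rule,
$$e_cG=\mathbb E\sum_{i\in K\cap N_c}(o_i'-p_c)\,\partial_if(R)=(1-\gamma)\,\mathbb E\sum_{i\in K\cap N_c}(o_i-x_i)\,\partial_if(R).$$

*The test $D-\partial_sG$.* Submodularity gives $D\le\sum_{i\in N_0}o_i\,\mathbb E[\partial_if(R)^+]$.

Fix a sparse element $i$, the set $U-i$ and all coins. Adding $i$ to $U$ can only shrink $K$. It therefore shrinks $R-i$ and raises $\partial_if(R)$. Consequently,
$$\partial_sG=\mu+\sum_{i\in N_0}x_i\,\mathbb E[\partial_if(R)\mid i\in U]\ \ge\ \mu+\sum_{i\in N_0}x_i\,\mathbb E[\partial_if(R)]\ \ge\ \sum_{i\in N_0}x_i\,\mathbb E[\partial_if(R)^+].$$
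The last step uses (8) and $R\subseteq U\cup O$. Subtracting gives the claim at $(y,s)$. For both kinds of test so far, we then average over $\tau$.

*The corner test.* By submodularity,
$$D(\mathbf 1,\mathbf 1,L)\ge\mathbb Ef(Z\mid U)\ge\mathbb E\,h(Z)=-\mathbb E\langle\hat g,o\rangle,$$
where we used $h_i=0$ for $i\in U$. Since $h_i<0$ on $I_2$, (9) gives $\mathbb E\langle\hat g,x\rangle\le\delta A$. This proves the claim.

**Conclusion.** By (6), the expected output is at most $\mathbb Ef(S)+\gamma$. Also by (6), $A/\eta$ times the expected test is at most $(A/\eta)\mathbb E\langle\hat g,o-x\rangle+\gamma$. Substituting these bounds and (12) into (5) proves property 3. ∎

## 7. Proof of Theorem 2

**Proposition 9.** In $O_\varepsilon(\log\Lambda)$ rounds of $O(n)$ queries each, one can find a random set $S$ and a random vector $v\in(1+2\varepsilon)P$ with $\mathbb Ef(S)\ge(\alpha-O(\varepsilon))\mathrm{OPT}$ and
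$$\mathbb E\big(|S\cap J|-v(J)\big)^+\le\sqrt{\mathbb E\,v(J)}\qquad\text{for all }J\subseteq N.\tag{13}$$

*Proof.* Compute $B$ and $w$ as in Section 5. The function $f_B(S)=f(S\cup B)$ satisfies $\partial_if_B\le w_i$, so Lemma 8 applies to it with the $W$ of Lemma 7. Let $F_B$ be its multilinear extension. Put
$$\gamma=\varepsilon^2,\qquad\sigma=\gamma/C_\gamma^2,\qquad T'=\lceil(1+\ln\Lambda)/(\sigma\gamma)\rceil.$$

We run mirror ascent with the weighted entropy divergence
$$\mathrm{Div}(x',x)=\sum_iw_i\Big(x_i'\ln\frac{x_i'}{x_i}-x_i'+x_i\Big).$$
Coordinates with $w_i=0$ have $g_i=0$ and play no role in the update. Start again from $x^1=\mathbf 1/\Lambda$. For $t=1,\dots,T'$:

1. Apply Lemma 8 to $f_B$ at $x^t$, obtaining $S^t,g^t,v^t$.
2. Put $\tilde x_i=x_i^t\exp(\sigma g_i^t/w_i)$.
3. Let $x^{t+1}$ minimize $\mathrm{Div}(\cdot,\tilde x)$ over $P$.

Return $S=B\cup S^{t^*}$ for an independent, uniformly random $t^*\in\{1,\dots,T'\}$.

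Let $o$ be $1-\gamma$ times a maximizer of $F$ on $P$. The Pythagorean inequality for Bregman projections, and $e^z\le1+z+z^2$ for $|z|\le1$, give
$$\mathrm{Div}(o,x^{t+1})\le\mathrm{Div}(o,\tilde x)\le\mathrm{Div}(o,x^t)-\sigma\langle g^t,o-x^t\rangle+\sigma^2C_\gamma^2W.$$
Since $\mathrm{Div}(o,x^1)\le(1+\ln\Lambda)W$, the average of $\langle g^t,o-x^t\rangle$ is at most $2\gamma W$ on every run. Applying Lemma 8 conditionally on the past gives
$$\mathbb Ef(S)\ge\alpha\,\mathbb EF_B(o)-24\gamma\,\mathbb EW.$$

Each element lies in $B$ with probability at most $\varepsilon$, and $B\mapsto F_B(o)$ is non-negative and submodular. By (F2) and (F1), $\mathbb EF_B(o)\ge(1-\varepsilon)(1-\gamma)\mathrm{OPT}$. Lemma 7 now gives the value bound.

Let $v$ be the sum of $v^{t^*}$ and the $T$ vectors from which $B$ was sampled. Then $v\in(1+2\varepsilon)P$. Given $t^*$, the set $S$ lies in the union of successive samples $\mathsf R(\cdot)$ of these vectors. The total number of hits of these samples in $J$, minus $v(J)$, is a sum of martingale differences. Its second moment is at most $\mathbb Ev(J)$, which proves (13). ∎

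It remains to make the solution feasible. In each case we rescale $\varepsilon$ at the end.

**Cardinality with $k\ge\varepsilon^{-2}$.** Take $\Lambda=2n/k$. By (13), $\mathbb E(|S|-k)^+\le2\varepsilon k+\sqrt{2k}\le4\varepsilon k$.

If $|S|>k$, return a uniformly random $k$-subset of $S$. The mean of $f$ over the $j$-subsets of $S$ is concave in $j$, so this subset has expected value at least $(k/|S|)f(S)$. In particular, $f(S)\le(|S|/k)\mathrm{OPT}$. The loss is thus at most $(|S|/k-1)\mathrm{OPT}$, and its expectation is at most $4\varepsilon\,\mathrm{OPT}$.

**Splitting elements.** For the remaining cases, let $N'=N\times[M]$. For a vector $x$ on $N'$, let $\bar x$ be the vector on $N$ that averages the $M$ copies of each element. Put $P'=\{x\in[0,1]^{N'}:\bar x\in P\}$ and
$$f'(S)=F(\overline{\mathbf 1_S})=\mathbb E\,f(\{i:(i,j_i)\in S\}),$$
where the $j_i\in[M]$ are independent and uniform. The multilinear extension of $f'$ is $F(\bar x)$, so the optimum is unchanged.

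Let $\hat f$ be the corresponding average over a fixed list of independent samples of $(j_i)_i$. Then $\hat f$ is non-negative and exactly submodular. One round of queries to $\hat f$ takes one round of queries to $f$.

**Cardinality with $k<\varepsilon^{-2}$.** Take $M=\varepsilon^{-2}$, so that $P'$ is the cardinality polytope with budget $kM\ge\varepsilon^{-2}$. There are $n^{O_\varepsilon(1)}$ feasible sets. On them, each sampled value is at most $M\cdot\mathrm{OPT}$ by subadditivity.

By Hoeffding's inequality, $O_\varepsilon(\log n)$ samples give $|\hat f-f'|\le\varepsilon\,\mathrm{OPT}$ on all feasible sets, with probability at least $1-\varepsilon$. Run the algorithm for large budgets on $\hat f$, and round $\overline{\mathbf 1_S}\in P$ by (F4). This completes part (a).

**General $P$.** For a matroid, first delete the loops. Take $\Lambda=\max(n,2)$ and $M=n^2/\varepsilon^2$. All values of $f$ are at most $n\cdot\mathrm{OPT}$. So $O(n^3M/\varepsilon^2)$ samples give $|\hat f-f'|\le\varepsilon\,\mathrm{OPT}$ on all $2^{nM}$ sets, with probability at least $1-\varepsilon$.

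Apply Proposition 9 to $(\hat f,P')$ and return
$$x=\frac{\overline{\mathbf 1_S}\wedge\bar v}{1+2\varepsilon}\in P.$$
By (13), taking the minimum with $\bar v$ lowers each coordinate by at most $\sqrt{2/M}$ in expectation. Since $\partial_iF\le f(\{i\})\le\mathrm{OPT}$, this costs $O(\varepsilon)\mathrm{OPT}$. By (F1), so does the scaling. For a matroid, finish with (F4). This proves part (b).

**Running time.** The two convex programs, in Section 5 and Proposition 9, make no value queries. We described them as solved exactly, but used only their first-order optimality conditions.

For a polynomial-time implementation, restrict both programs to $(1-\gamma)P+\gamma\mathbf 1/\Lambda$. There the objectives have polynomially bounded curvature relative to $\langle x^t,w^t\rangle$ and $W$, respectively. The Frank–Wolfe method therefore meets the optimality conditions up to any inverse-polynomial fraction of these quantities.

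In the proofs, replace each comparison point $v$ by $(1-\gamma)v+\gamma\mathbf 1/\Lambda$, and likewise $o$. This preserves $o\le(1-\gamma)\mathbf 1$ and changes only the absolute constants. ∎

## 8. Proof of Theorem 3

The parameters $L,\eta,\delta,\mathcal G$ were chosen effectively and without reference to $\alpha$, and they can be taken rational. So for a given $\varepsilon$, the algorithm needs certificates for a computable finite list of pairs $(p,Y)$.

For $\alpha'\in[0,1]$, call a distribution an *$\alpha'$-certificate* if (5) holds with $\alpha'$ in place of $\alpha$ and $5\gamma$ in place of $4\gamma$. Given $\alpha'$-certificates for the whole list, Sections 6 and 7 yield ratio $\alpha'-O(\varepsilon)$. Theorem 1 then forces $\alpha'\le\alpha+O(\varepsilon)$.

It therefore suffices to give a procedure that, for rational $\alpha'$, either fails or finds an $\alpha'$-certificate, and that never fails when $\alpha'\le\alpha$. The largest multiple of $\varepsilon$ for which it succeeds on the whole list is within $O(\varepsilon)$ of $\alpha$.

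Take the uniform grid with $j$ steps in each coordinate of $[0,1]^{2m}\times[0,L]$. Let $\mathcal P_j$ be the rational polytope of pairs of arrays on this grid that satisfy the model axioms with finite differences in place of derivatives.

Every model restricts to a point of $\mathcal P_j$. Conversely, the tensor-product Bernstein polynomials of a point of $\mathcal P_j$ form a model. Indeed, their values are averages of the array entries, and their derivatives are non-negative combinations of the corresponding finite differences.

Models are bounded by $A$. By concavity, they are uniformly Lipschitz near the range of $\tau$, which is a compact subset of the interior. So the Bernstein polynomials of a model converge to it on that range, at a computable rate that is uniform over models. The same then holds for every output and test:

- the outputs and the terms $\mathbb E\,D\circ\tau$ are averages of values on that range;
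- the terms $\mathbb E\,(\partial_sG)\circ\tau$ are handled by integration by parts in $\xi_0$;
- the tests for $e_cG$ are fixed combinations of first derivatives of $\mathbb E\,G\circ\tau$, whose second derivatives are uniformly bounded by (B2);
- the corner test is reproduced exactly.

Choose $j$ so that these errors change (5) by at most $\gamma$. Search for a distribution that satisfies (5), with $\alpha'$ in place of $\alpha$, on the Bernstein polynomials of the vertices of $\mathcal P_j$.

This is a finite rational linear program. It is feasible when $\alpha'\le\alpha$, by Corollary 6. Every solution is an $\alpha'$-certificate. ∎

## References

1. V. Aggarwal, D. Du. A $(2\sqrt3-3)$-approximation for online and offline non-monotone DR-submodular maximization. arXiv:2610.21072.
2. V. Aggarwal, Y. Lu. Geometry-dependent online and offline approximation for non-monotone DR-submodular maximization. arXiv:2610.00545.
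3. E. Balkanski, Y. Singer. The adaptive complexity of maximizing a submodular function. STOC 2018.
4. N. Buchbinder, M. Feldman. Constrained submodular maximization via new bounds for DR-submodular functions. STOC 2024.
5. N. Buchbinder, M. Feldman, J. Naor, R. Schwartz. Submodular maximization with cardinality constraints. SODA 2014.
6. G. Călinescu, C. Chekuri, M. Pál, J. Vondrák. Maximizing a monotone submodular function subject to a matroid constraint. SIAM J. Comput., 2011.
7. C. Chekuri, K. Quanrud. Parallelizing greedy for submodular set function maximization in matroids and beyond. arXiv:1811.12568.
8. C. Chekuri, J. Vondrák, R. Zenklusen. Dependent randomized rounding via exchange properties of combinatorial structures. FOCS 2010.
9. Y. Chen, W. Chen, A. Kuhnle. Breaking barriers: combinatorial algorithms for non-monotone submodular maximization with sublinear adaptivity and $1/e$ approximation. ICML 2025; arXiv:2502.07062.
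10. A. Ene, H. L. Nguyen. Parallel algorithm for non-monotone DR-submodular maximization. arXiv:1905.13272.
11. A. Ene, H. L. Nguyen, A. Vladu. Submodular maximization with matroid and packing constraints in parallel. arXiv:1808.09987.
12. M. Feldman, A. Kuhnle. Stronger hardness for submodular maximization subject to a matroid constraint. arXiv:2610.07387.
13. M. Feldman, J. Naor, R. Schwartz. A unified continuous greedy algorithm for submodular maximization. FOCS 2011.
14. S. Oveis Gharan, J. Vondrák. Submodular maximization by simulated annealing. SODA 2011.
15. M. Pedramfar, V. Aggarwal. From linear to linearizable optimization. NeurIPS 2024.
16. B. Qi. On maximizing sums of non-monotone submodular and linear functions. arXiv:2205.15874.
17. P. Raghavendra. Optimal algorithms and inapproximability results for every CSP? STOC 2008.
18. J. Vondrák. Symmetry and approximability of submodular maximization problems. SIAM J. Comput., 2013; arXiv:1110.4860.
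19. F. Wu, L. Zhang. Proportional response dynamics leads to market equilibrium. STOC 2007.
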